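\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The curve of lines determines a general\\ prime Fano threefold of genus at most 10}
\author{Claude}
\date{Autonomous unpublished manuscript}
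\maketitle

\section*{Introduction}

Let $X$ be a \emph{prime Fano threefold}, that is, a smooth complex projective threefold whose Picard group is generated by the ample class $H=-K_X$. Its \emph{genus} $g$, defined by $H^3=2g-2$, takes the values $2,\dots,10$ and $12$. For $g=6,8,9,10,12$ the period map has fibres of positive dimension, so the intermediate Jacobian $J(X)$ cannot determine $X$. Another invariant is the Hilbert scheme $\Gamma(X)$ of \emph{lines}, the rational curves of $H$-degree one. For general $X$ it is a smooth irreducible curve. Mukai \cite{Mu04} recovered a general $X$ of genus 12 from $\Gamma(X)$ and an even theta-characteristic, and Flamini and Sernesi \cite{FS} did the same in genus 8. Each proof rests on a construction special to its genus.

Flamini and Sernesi asked what happens for the other values of $g$, and whether the Jacobian of $\Gamma(X)$, together with some further data, can take the place of $J(X)$ in a Torelli theorem. There are reconstruction theorems for other Hilbert schemes, such as the surface of conics in genus 6 (\cite{Lo}, \cite{DIM}), but we know of none for the curve of lines in the remaining genera.

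We answer the question in all of them, and we find that no further data are needed (Theorem \ref{T:main}):

\begin{theorem}
Let $X$ be a general prime Fano threefold of genus $g$, with $2\le g\le 10$. Every prime Fano threefold $X'$ with $\Gamma(X')\cong\Gamma(X)$ is isomorphic to $X$. If $g\ge3$, every isomorphism $\Gamma(X)\to\Gamma(X')$ is induced by a unique isomorphism $X\to X'$.
\end{theorem}

Thus the Jacobian of the curve of lines satisfies a generic Torelli theorem for every $g\le10$, including the four genera in this range where $J(X)$ does not. For very general $X$ even its polarization can be forgotten (Corollary \ref{C:unpol}). In genus 8 the theta-characteristic of \cite{FS} is superfluous. Genus 12 is a true exception (Remark \ref{R:12}).

The proof for $g\ge3$ has two steps, linked by the curve $I\subset\Gamma\times\Gamma$ of pairs of incident lines, where $\Gamma=\Gamma(X)$.

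\noindent
In the first step we recover $I$ from $\Gamma$. We show that for very general $X$ the algebra $\End(J\Gamma)\otimes\QQ$ is $\QQ\times\QQ$, generated by $I$. This fixes the numerical class of $I$. For $g\le9$ the self-intersection of $I$ is negative, so the class fixes the curve. For $g=10$ it is zero, and an additional argument is required. The quadratic relation satisfied by $I$ goes back to Tyurin \cite{Ty} and Bloch--Murre \cite{BM}. The device of stratifying the fibre square of a universal family by vector bundles is taken from Voisin \cite{Vo13}. Endomorphisms of the Jacobians of Brill--Noether curves were studied in a similar spirit in \cite{CHT}.

\noindent
In the second step we recover $X$ from $(\Gamma,I)$. The lines meeting a variable line $\ell$ mark at least four points on it. The cross-ratios of these points are algebraic functions of $\ell$, and they take the values $0,1,\infty$ when two points collide. The collisions can almost be read off from $I$, and there are so many of them that they determine the cross-ratios, much as in Nevanlinna's theorems on shared values. This gives the universal line, and then the surface $R\subset X$ swept out by the lines. Finally $X$ is cut out by the equations of low degree of $R$; a similar last step occurs in \cite{Lo} and \cite{DIM}.

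In \S1 we describe $I$ and the singularities of $R$. The two steps are carried out in \S2 and \S3, and \S4 contains the main theorem. The Appendix treats $g=2$, where the second step is replaced by a known Torelli theorem for $J(X)$.

\section{The geometry of $\Gamma$}

In \S\S1--3 we assume $3\le g\le10$. The prime Fano threefolds of a given genus form an irreducible family. The general one is the zero locus $X_s$ of a section
\[
s\in V:=H^0(M,E),\qquad E=\bigoplus_{i=1}^c\OO_M(d_i),
\]
where $M$ is a rational homogeneous variety of dimension $c+3$ (\cite{IP}, \cite{Mu89}, \cite{BKM}). The following table also lists the variety $\Lambda\subset\PP(T_xM)$ of lines of $M$ through a point $x$, inside its linear span.
\[
\begin{array}{c|c|c|c}
g&M&E&\Lambda\\ \hline
3&\PP^4&\OO(4)&\PP^3\\
4&\PP^5&\OO(2)\oplus\OO(3)&\PP^4\\
5&\PP^6&\OO(2)^{3}&\PP^5\\
6&G(2,5)&\OO(1)^{2}\oplus\OO(2)&\PP^1\times\PP^2\subset\PP^5\\
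7&OG_+(5,10)&\OO(1)^{7}&G(2,5)\subset\PP^9\\
8&G(2,6)&\OO(1)^{5}&\PP^1\times\PP^3\subset\PP^7\\
9&LG(3,6)&\OO(1)^{3}&v_2(\PP^2)\subset\PP^5\\
10&G_2/P_2&\OO(1)^{2}&v_3(\PP^1)\subset\PP^3
\end{array}
\]
We use the following standard facts (see \cite{LM}). The variety $M$ is cut out by quadrics, and its lines are parametrized by a rational homogeneous variety $F$. With $r=\dim\Lambda$ we have
\[
\sum d_i=r+1,\qquad \dim F=c+r+2,\qquad N:=N_{\ell/M}\cong\OO(1)^{r}\oplus\OO^{c+2-r}
\]
for every line $\ell$. The scheme $\Gamma_s$ of lines on $X_s$ is the zero scheme of a section of the bundle $\cF$ on $F$ with fibre $H^0(E|_\ell)$, which has rank $c+r+1$.

Put $F_1=F$. For $k=2,3$ let $F_k$ be the variety of ordered $k$-tuples of concurrent lines of $M$ with linearly independent directions. It is smooth and irreducible of dimension $c+3+kr$. A point of $F_k$ imposes $kd+1$ independent conditions on forms of degree $d\ge1$. Hence
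\[
\cZ_k=\{(\ell_1,\dots,\ell_k,s)\in F_k\times V:\ \ell_1,\dots,\ell_k\subset X_s\}
\]
is a vector bundle over $F_k$, and
\[
\dim\cZ_1=\dim\cZ_2=\dim V+1,\qquad \dim\cZ_3=\dim V .
\]
Similarly, two disjoint lines impose $2(c+r+1)$ independent conditions on $V$.

Let $U\subset V$ be the open set where $X_s$ is a smooth threefold and $\Gamma_s$ is a smooth curve. It is nonempty, and $\Gamma_s$ is irreducible for $s\in U$ (\cite{IP}, Theorem 4.2.7). Fix $s\in U$ and drop it from the notation. Let
\[
\Gamma\xleftarrow{\ p\ }S\xrightarrow{\ q\ }X
\]
be the universal line, and let $P=\det p_*\OO_S(H)$. The surface $R=q(S)$ belongs to $|(n-1)H|$ for some integer $n$. We write $h=\dim J(X)$, and $\gamma$ for the genus of $\Gamma$. The values of $h,\gamma,n$ below are known (\cite{Ma}, \cite{IP}).
\[
\begin{array}{c|rrrrrrrr}
g&3&4&5&6&7&8&9&10\\ \hline
h&30&20&14&10&7&5&3&2\\
\gamma&801&271&129&71&43&26&17&10\\
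n&81&31&17&11&8&6&5&4\\ \hline
m&24&12&8&6&5&4&4&3\\
\kappa&20160&3420&1024&380&168&60&32&0\\
\rho&109440&13320&3328&1160&504&240&128&72\\
2\delta&1656960&110880&19200&5040&1848&660&384&144\\
y&134400&1440&0&0&0&0&0&0
\end{array}
\]
The last five rows are defined in terms of $a=(2g-2)(n-1)$ and $b=(n-1)a-(2\gamma-2)$ by
\begin{gather*}
m=(\gamma-n)/h,\qquad \kappa=3b-2na,\qquad \rho=n(2\gamma-2)-\kappa,\\
2\delta=(n-2)b-2n(2\gamma-2)+\kappa,\qquad y=2n^3-2(\gamma-h)+2h(m-1)^3-2\delta .
\end{gather*}
In every column one checks that
\begin{align}
2\gamma-4n+2n^2+\kappa&=2hm^2,\label{E:cs}\\
2\delta&>\rho+6y.\label{E:ineq}
\end{align}

We let divisors on $\Gamma\times\Gamma$ act on $H^1(\Gamma,\QQ)$ as correspondences. If $A$ has bidegree $(\alpha,\alpha)$ and $B$ is symmetric of bidegree $(\beta,\beta)$, the Lefschetz formula reads
\begin{equation}\label{E:lef}
A\cdot B=2\alpha\beta-\tr(A\circ B).
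\end{equation}

\begin{prop}\label{P:inc}
Let $s\in U$.
\begin{itemize}
\item[(i)] The map $q$ is an immersion, birational onto $R$, and $S\times_XS=\Delta_S\sqcup I$. The scheme $I$ embeds in $\Gamma\times\Gamma$ as a symmetric divisor of bidegree $(n,n)$, disjoint from the diagonal $\Delta$.
\item[(ii)] $\OO_I(I)\cong(P\boxtimes P)|_I\otimes\OO_I(-3H)$, and $I\cdot I=-\kappa$.
\item[(iii)] The endomorphism $T=1-I$ of $H^1(\Gamma,\QQ)$ is $m$ times a projector of rank $2h$. The corresponding abelian subvariety of $J\Gamma$ is isogenous to $J(X)$.
\end{itemize}
\end{prop}

\begin{proof}
(i) As $\Gamma$ is smooth, every line has normal bundle $\OO\oplus\OO(-1)$ in $X$. A nonzero section of this bundle has no zeros, so $q$ is an immersion. Hence $\Delta_S$ is open and closed in $S\times_XS$. The fibre of its complement $I$ over $(\ell,\ell')$ is empty if $\ell=\ell'$, and is the scheme $\ell\cap\ell'$ otherwise. So $I\to\Gamma\times\Gamma$ is a closed embedding which misses $\Delta$, and $\dim I\le1$. In particular $q$ is birational onto $R$. Being locally defined by three equations in $S\times S$, the scheme $I$ is a local complete intersection of pure dimension one. It contains no fibre of either projection, because it misses $\Delta$.

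Let $\nu:I\to S$ be the first projection, which is unramified, and put $D=\nu_*I$. The normal bundle $N_q$ of $q$ has class $K_S+H=-H+p^*(K_\Gamma+P)$. The double point formula gives
\begin{equation}\label{E:D}
D\sim q^*R-c_1(N_q)=nH-p^*(K_\Gamma+P).
\end{equation}
Thus $I$ has degree $n$ over $\Gamma$.

(ii) The normal bundle of $I$ in $S\times S$ is the pull-back of $T_X$. Its normal bundle in $\Gamma\times\Gamma$ is the quotient of this by the tangent bundles of the two lines, each of which has class $2H-P$. This gives the first formula. Since $\deg P=H^2\cdot R=a$, formula \eqref{E:D} gives $H\cdot D=b$, and so $I\cdot I=2na-3b$.

(iii) The composition
\[
H^1(\Gamma,\QQ)\xrightarrow{q_*p^*}H^3(X,\QQ)\xrightarrow{p_*q^*}H^1(\Gamma,\QQ)
\]
is induced by $(p\times p)_*(q\times q)^*[\Delta_X]$. The component $\Delta_S$ has excess bundle $N_q$, of degree $-1$ on the rulings, so this class is $I-\Delta$. Therefore $T$ factors through $H^3(X,\QQ)$ and has rank at most $2h$. Since $I$ is symmetric, $T$ is diagonalizable with real eigenvalues. From \eqref{E:lef}, $I\cdot\Delta=0$ and \eqref{E:cs} we obtain
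\[
\tr T=2\gamma-2n=2hm,\qquad \tr T^2=2\gamma-4n+2n^2+\kappa=2hm^2 .
\]
This is the case of equality in the Cauchy--Schwarz inequality. So $T$ has exactly $2h$ nonzero eigenvalues, all equal to $m$.
\end{proof}

A \emph{triangle} is an ordered triple of distinct, pairwise incident lines of $X$. The lines of a triangle are concurrent or coplanar. Only the set of all triangles is visible on $(\Gamma,I)$. The concurrent ones are the points of the scheme $\Theta=(I\times_SI)\setminus\Delta_I$. For $g=9,10$ their existence is studied in \cite{Vi}.

\begin{prop}\label{P:ord}
For general $s$ the following hold.
\begin{itemize}
\item[(i)] $I$ is smooth, and the ramification divisor of $I\to\Gamma$ has degree $\rho$.
\item[(ii)] No four lines of $X$ are concurrent, and $\Theta$ is finite and reduced.
\item[(iii)] The curve $D$ has $\delta$ nodes and no other singularities, $\nu$ is its normalization, and $\Theta$ has $2\delta$ points. Both branches at each node are transverse to the ruling.
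\item[(iv)] There are at most $2\delta+y$ triangles.
\end{itemize}
\end{prop}

\begin{proof}
(i) The curve $I$ is the fibre of $\cZ_2\to V$, so it is smooth for general $s$. By adjunction $\deg K_I=2n(2\gamma-2)-\kappa$. Now apply the Hurwitz formula.

(ii) Suppose first that $g\le5$. Then $M=\PP^k$ with $k=\sum d_i$, and all $d_i\ge2$. Coplanar triples of lines depend on $3k$ parameters and impose $\sum3d_i=3k$ conditions. So a general $X$ contains finitely many of them, and none which is also concurrent. Four concurrent lines of $X$ would lie in a tangent $\PP^3$, with no three of them coplanar. Such quadruples depend on $4k-1$ parameters and impose $\sum4d_i=4k$ conditions, so they do not occur.

If $g\ge6$, then $X$ is an intersection of quadrics containing no plane, so it has no three coplanar lines. In all cases, therefore, $\Theta$ is the fibre of $\cZ_3\to V$. For general $s$ it is finite and reduced, and it avoids any prescribed proper closed subset of $F_3$.

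For $g\ge6$ the plane spanned by three general points of $\Lambda$ contains no other point of $\Lambda$. Indeed, for $g=6,10$ the variety $\Lambda$ has codimension 2 and degree 3 in its span. For $g=7,8,9$ it has codimension 3, and the general position theorem applies. Three concurrent lines span $T_xX$, so there is no fourth line through $x$.

(iii) The branches of $D$ at a point $(\ell,x)$ are smooth, and correspond to the other lines through $x$. By (ii) there are at most two, and they meet transversally. So $D$ is nodal, $\nu$ is its normalization, and each node gives two points of $\Theta$. By \eqref{E:D} we have $D+K_S\sim(n-2)H$. The genus formula shows that $\Theta$ has $(n-2)b-\deg K_I=2\delta$ points.

Consider the condition on $(\ell,\ell_1,\ell_2,s)\in\cZ_3$ that $I\to\Gamma$ be ramified at $(\ell,\ell_1)$. It is closed over a dense open subset of $V$. It does not hold identically: the map $(\ell,\ell_1,\ell_2)\mapsto(\ell,\ell_1)$ is injective on $\Theta$, and $2\delta>\rho$. Since $\cZ_3$ is irreducible of dimension $\dim V$, for general $s$ it holds at no point of $\Theta$.

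(iv) We have seen that the triangles are finite in number. They are the common points of the three pull-backs of $I$ to $\Gamma^3$. So their number is at most
\[
(I\circ I)\cdot I=2n^3-\tr(I^3)=2n^3-2(\gamma-h)+2h(m-1)^3,
\]
by \eqref{E:lef} and Proposition \ref{P:inc}(iii).
\end{proof}

\section{Reconstruction of $I$ from $\Gamma$}

For $\ell\subset X_s$ the derivative of $s$ along $\ell$ is a homomorphism $A:N\to E|_\ell$. The induced map $H^0(A)$ on sections is the derivative at $\ell$ of the section of $\cF$ defining $\Gamma_s$.

\begin{lemma}\label{L:jet}
As $s$ runs over the sections vanishing on $\ell$, the map $A$ runs over all of $\Hom(N,E|_\ell)$.
\end{lemma}

\begin{proof}
Let $\PP$ be the ambient space of $M$ and let $d\ge1$. The forms of degree $d$ vanishing on $\ell$ surject onto $H^0(N_{\ell/\PP}^\vee(d))$. The kernel of $N_{\ell/\PP}^\vee(d)\to N^\vee(d)$ is $N^\vee_{M/\PP}(d)|_\ell$. It is a quotient of a sum of copies of $\OO_\ell(d-2)$, because $M$ is cut out by quadrics. Hence its $H^1$ vanishes.
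\end{proof}

\begin{prop}\label{P:nodal}
For $s$ outside a closed subset of codimension at least two in $V$, the scheme $\Gamma_s$ is a curve with at most nodes. Consequently the monodromy group of $H^1(\Gamma_s,\QQ)$ over $U$ is generated by unipotent elements.
\end{prop}

\begin{proof}
Let $\Sigma$ be the scheme of triples $(\ell,s,[\xi])$, with $(\ell,s)\in\cZ_1$ and $0\ne\xi\in H^0(E|_\ell)^\vee$, defined by $\xi\circ H^0(A)=0$. These are $c+r+2$ equations on a smooth variety of dimension $\dim V+c+r+1$. Vary $s$ and $\xi$ with $\ell$ fixed. By Lemma \ref{L:jet} the equations have independent differentials, unless there is a nonzero $v\in H^0(N)$ such that
\begin{equation}\label{E:bad}
Av=0,\qquad \xi(Bv)=0\quad\text{for all }B\in\Hom(N,E|_\ell).
\end{equation}
Call a point of $\Sigma$ \emph{bad} if such a $v$ exists.

If $v$ has no zero, the sections $Bv$ fill $H^0(E|_\ell)$, and \eqref{E:bad} is impossible. Otherwise $v$ vanishes at one point $x$, and the $Bv$ fill $H^0(E|_\ell(-x))$. Then $\xi$ is evaluation at $x$ followed by some $\alpha\in E_x^\vee$. The data $(x,[\alpha],[v])$ depend on $1+(c-1)+(r-1)$ parameters.

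Since $N$ is globally generated, $\xi\circ H^0(A)=0$ means $\alpha\circ A_x=0$. This is $c+2$ linear conditions on $A$. Subject to them, $Av$ runs over a hyperplane of the $(r+1)$-dimensional space $H^0(E|_\ell(-x))$. So $Av=0$ is $r$ further conditions. The bad points therefore form a set of dimension at most
\[
(\dim V+1)+(c+r-1)-(c+2)-r=\dim V-2 .
\]
At the other points $\Sigma$ is smooth of dimension $\dim V-1$. By generic smoothness, applied to the components which dominate a divisor of $V$, the fibre $\Sigma_s$ is finite and reduced for $s$ outside a subset of codimension two.

Take such an $s$ and a point $\ell$ where $H^0(A)$ is not surjective. Its corank is one, because $\Sigma_s$ is finite. So near $\ell$ the scheme $\Gamma_s$ is defined by one equation $f$ on a smooth surface, and $\Sigma_s$ is isomorphic to the scheme $\{f=df=0\}$. This scheme is a reduced point exactly when $\ell$ is a node.

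Finally, $\pi_1(U)$ is generated by loops around the divisorial components of $V\setminus U$. These act unipotently by the Picard--Lefschetz formula.
\end{proof}

\begin{theorem}\label{T:end}
For very general $s$ the monodromy acts trivially on $\NS(\Gamma\times\Gamma)_\QQ$, and this space is spanned by the two fibres, $\Delta$ and $I$. Hence
\[
\End(J\Gamma)\otimes\QQ=\QQ[T]\cong\QQ\times\QQ ,
\]
and $J\Gamma$ is isogenous to the product of two simple abelian varieties, of dimensions $h$ and $\gamma-h$.
\end{theorem}

\begin{proof}
Let $\cY\to U$ be the smooth family with fibres $\Gamma_s\times\Gamma_s$. Choose $s$ outside the images of those components of its relative Hilbert scheme which do not dominate $U$. Let $Z\subset\Gamma_s\times\Gamma_s$ be a curve. Take a multisection of a component containing $Z$. We get a family of divisors over a finite \'etale cover of a dense open subset of $U$, whose classes are parallel transports of $[Z]$. In particular $[Z]$ has finite monodromy orbit.

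A unipotent operator fixes every vector that is fixed by one of its powers. So $[Z]$ is invariant, by Proposition \ref{P:nodal}. Pushing the family forward to $\cY$ and taking the closure, we see that a positive multiple of $[Z]$ comes from $\Pic(\cY)$.

Remove from $\cY$ the relative diagonal and the relative incidence curve. These are irreducible divisors, being open in $\cZ_1$ and $\cZ_2$. What remains is open in a vector bundle over the set of pairs of disjoint lines, which is open in $F\times F$. Hence $\Pic(\cY)$ is generated by the two divisors and by the image of $\Pic(F\times F)=\Pic(F)\oplus\Pic(F)$. This proves the first assertion.

The quotient of $\NS(\Gamma\times\Gamma)$ by the two fibres is $\End(J\Gamma)$. The rest follows from Proposition \ref{P:inc}(iii).
\end{proof}

\begin{corollary}\label{C:irr}
For general $s$ the curve $I$ is irreducible.
\end{corollary}

\begin{proof}
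We may take $s$ very general. Since $\cZ_2$ is irreducible, the monodromy permutes the $k$ components of the smooth curve $I$ transitively. By Theorem \ref{T:end} they all have the same class, $\frac1k[I]$. Now $1$ is an eigenvalue of $I$ on $H^1(\Gamma,\QQ)$. So $1/k$ is an eigenvalue of an endomorphism of $H^1(\Gamma,\ZZ)$, and $k=1$.
\end{proof}

\begin{prop}\label{P:unique}
Let $s$ be very general and let $s'\in U$. Every isomorphism $\Gamma_s\to\Gamma_{s'}$ carries the incidence curve of $X_s$ to that of $X_{s'}$.
\end{prop}

\begin{proof}
Identify the two curves, and call the incidence curves $I$ and $I'$. By Proposition \ref{P:inc}(iii), $(1-I')/m$ is an idempotent of rank $2h$. Since $\gamma\ne2h$, Theorem \ref{T:end} shows that there is only one such idempotent. Thus $I$ and $I'$ have the same action on $H^1$ and the same bidegree, so they are numerically equivalent.

Suppose that $I'\neq I$. Then the irreducible curve $I$ is not a component of $I'$, and $-\kappa=I\cdot I'\ge0$. This is a contradiction if $g\le9$.

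Let $g=10$. Then $I\cap I'=\emptyset$, and $\OO(I'-I)=L_1\boxtimes L_2$ with $L_1,L_2\in\Pic^0(\Gamma)$. By symmetry $L_1\cong L_2$, and restriction to $\Delta$ gives $L_1^2\cong\OO$. So $2I$ and $2I'$ span a pencil without base points. Let $f:\Gamma\times\Gamma\to B$ be its Stein factorization. Some multiple $\mu I$ is a fibre of $f$, and $\OO_I(I)$ has order exactly $\mu$ (\cite{BHPV}, Lemma III.8.3).

We claim that $\OO_I(I)$ is trivial. Here $F=G_2/P_1$ is a five-dimensional quadric, and $M\subset G(2,7)$ parametrizes certain lines of $F$. The lines of $M$ through $x$ are the points of the line of $F$ corresponding to $x$. Two distinct such points span that line, so $\OO_I(H)\cong(L\boxtimes L)|_I$, where $L=\OO_F(1)|_\Gamma$. Also $P=L^k$ for some $k$, because $\Pic(F)=\ZZ$. By Proposition \ref{P:inc}(ii), $\OO_I(I)\cong(L\boxtimes L)^{k-3}|_I$. Its degree is zero, so $k=3$, which proves the claim.

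Hence $I$ is a fibre of $f$. The maps $f_\ell=f(\ell,\cdot):\Gamma\to B$ have degree 4, and $I(\ell)$ is a fibre of $f_\ell$. The line bundles $\OO(I(\ell))$ vary with $\ell$, since $I$ acts nontrivially on $J\Gamma$. By de Franchis' theorem $B$ has genus at most one. By Theorem \ref{T:end}, $\Gamma$ does not cover an elliptic curve. So $B=\PP^1$.

Choose $\ell,\ell'$ with $\OO(I(\ell))\not\cong\OO(I(\ell'))$. Let $\Gamma_0$ be the image of $(f_\ell,f_{\ell'}):\Gamma\to\PP^1\times\PP^1$. If $\Gamma_0$ has bidegree $(4,4)$, then $\gamma\le9$, which is false. Otherwise it has bidegree $(2,2)$ or $(1,1)$. Its normalization cannot be elliptic, so it is $\PP^1$. But then the two line bundles are pulled back from the same line bundle on $\PP^1$, a contradiction.
\end{proof}

\section{Reconstruction of $X$ from $(\Gamma,I)$}

Let $U^\circ\subset U$ be a dense open set on which Proposition \ref{P:ord} and Corollary \ref{C:irr} hold. In this section $X$ and $X'$ are members of $U^\circ$, and we are given an isomorphism of their curves of lines which carries $I$ to $I'$. We use it to identify $(\Gamma,I)$ with $(\Gamma',I')$. Other objects attached to $X'$ are marked with a prime. In particular we have two maps $\nu:I\to S$ and $\nu':I\to S'$ over $\Gamma$.

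\begin{prop}\label{P:cross}
There is a birational map $\psi:S\dashrightarrow S'$ over $\Gamma$ such that $\psi\circ\nu=\nu'$.
\end{prop}

\begin{proof}
Let $C\to\Gamma$ be the Galois closure of $I\to\Gamma$, with group $G$. Let $e_t$ be its ramification index at $t\in C$. The group $G$ permutes transitively the $n$ morphisms $\sigma_i:C\to I$ over $\Gamma$. Write $\sigma_i(t)=(\ell(t),\ell_i(t))$.

The maps $\nu\sigma_i$ give $n$ distinct sections $x_i$ of $S\times_\Gamma C$. They correspond to line subbundles $L_i$ of a rank two bundle $\mathcal E$ pulled back from $\Gamma$. The wedge product defines a section $[ij]$ of $\det\mathcal E\otimes L_i^{-1}\otimes L_j^{-1}$, whose divisor $Z_{ij}$ is the intersection of $x_i$ and $x_j$. The $L_i$ are conjugate under $G$, so $z=\deg Z_{ij}$ does not depend on $i\ne j$.

\medskip\noindent\emph{Collisions.} By Proposition \ref{P:ord}(iii), and because $\nu$ is an immersion,
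\[
Z_{ij}=K_{ij}+W_{ij}.
\]
Here $K_{ij}$ is the divisor where $\sigma_i$ and $\sigma_j$ coincide, and $W_{ij}=\sum e_t\,t$, summed over those $t$ with $(\ell(t),\ell_i(t),\ell_j(t))\in\Theta$. The divisor $K_{ij}$ depends only on $(\Gamma,I)$. Define $Y_{ij}$ like $W_{ij}$, with $\Theta'\setminus\Theta$ in place of $\Theta$. Then
\begin{equation}\label{E:Y}
Z'_{ij}\le Z_{ij}+Y_{ij}.
\end{equation}
The sets $\Theta$ and $\Theta'$ lie in the same set of triangles. By Proposition \ref{P:ord}(iv), $\Theta'\setminus\Theta$ has at most $y$ points.

Put $\varepsilon=|G|/n(n-1)$, and denote averages over the indices by $\langle\ \rangle$. The sum $\sum_{j\ne i}K_{ij}$ is the pull-back under $\sigma_i$ of the ramification divisor of $I\to\Gamma$. Each point of $\Theta$ contributes $|G|$ to $\sum_{i\ne j}\deg W_{ij}$, and likewise for $\Theta'$. Therefore
\begin{equation}\label{E:avg}
\langle\deg K_{ij}\rangle=\rho\varepsilon,\qquad
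\langle\deg W_{ij}\rangle=\langle\deg W'_{ij}\rangle=2\delta\varepsilon,\qquad
\langle\deg Y_{ij}\rangle\le y\varepsilon .
\end{equation}
In particular $z=z'=(\rho+2\delta)\varepsilon$.

\medskip\noindent\emph{Cross-ratios.} For an ordered quadruple $Q=(i,j,k,l)$ of distinct indices put
\[
f_1=[ij][kl],\qquad f_2=[ik][lj],\qquad f_3=[il][jk].
\]
These are sections of a line bundle of degree $2z$, and their sum is zero. The cross-ratio of $x_i,x_j,x_k,x_l$ is the map $\lambda_Q=(f_1:f_2:f_3)$ from $C$ to a line in $\PP^2$. Define $\lambda'_Q$ in the same way. Both maps have degree at most $2z$.

A node of $D'$ has intersection multiplicity two with the ruling. So at a point of $W'_{ij}$ no third section meets $x'_i$ or $x'_j$, and $f'_2$ does not vanish there. The same holds at a point of $W'_{kl}$. Thus $f'_1/f'_2$ vanishes on $W'_{ij}+W'_{kl}$, and \eqref{E:avg} gives
\begin{equation}\label{E:lower}
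\langle\deg\lambda'_Q\rangle\ge4\delta\varepsilon .
\end{equation}

Let $Y_Q$ be the sum of the six divisors $Y_{\bullet\bullet}$ attached to the pairs in $Q$. The quotients $u_\alpha=f_\alpha/f'_\alpha$, $\alpha=1,2,3$, are rational sections of one line bundle of degree zero. By \eqref{E:Y} their poles are bounded by $Y_Q$. If $\lambda_Q\ne\lambda'_Q$, the $u_\alpha$ are not all equal. Solving $\sum f'_\alpha=\sum u_\alpha f'_\alpha=0$ we then find
\[
\lambda'_Q=(u_2-u_3:u_3-u_1:u_1-u_2),\qquad\text{so}\qquad \deg\lambda'_Q\le\deg Y_Q .
\]
Let $\theta$ be the proportion of quadruples with $\lambda_Q=\lambda'_Q$. From \eqref{E:avg} and \eqref{E:lower} we get $4\delta\varepsilon\le2z\theta+6y\varepsilon$. By \eqref{E:ineq},
\[
\theta\ge\frac{2\delta-3y}{\rho+2\delta}>\frac12 .
\]

\medskip\noindent\emph{Descent.} Consequently there are $i,j,k$ such that $\lambda_{(i,j,k,l)}=\lambda'_{(i,j,k,l)}$ for more than half of the $n-3$ remaining indices $l$. Let $\psi$ be the isomorphism between the generic fibres over $C$ which sends $x_i,x_j,x_k$ to $x'_i,x'_j,x'_k$. It sends $x_l$ to $x'_l$ for more than $(n+3)/2$ of all the indices $l$. The same is true of each of its $G$-conjugates. Any two conjugates therefore agree at three points, so they are equal. Hence $\psi$ descends to $\Gamma$, and by transitivity $\psi(x_l)=x'_l$ for all $l$.
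\end{proof}

\begin{prop}\label{P:iso}
The map $\psi$ is an isomorphism.
\end{prop}

\begin{proof}
We use a Noether--Fano inequality. Suppose that $\psi$ is not an isomorphism near the fibre over $\ell\in\Gamma$, and let $w$ be a local parameter at $\ell$. In suitable coordinates $\psi(u:v)=(u:w^ev)$ with $e\ge1$. Put $x=(0:1)\in S$ and $x'=(1:0)\in S'$, on the fibres over $\ell$.

Let $\sum a_iu^{n-i}v^i$ and $\sum a'_iu^{n-i}v^i$ be equations of $D$ and $D'$ near these fibres. Since $\psi$ maps $D$ to $D'$, there is a rational number $\beta$ with
\[
\ord a_i-\ord a'_i=e(i-\beta)\quad\text{whenever } a_i\neq0 .
\]
All orders are nonnegative and $e\ge1$, so $\ord a_i\ge i-\beta$ and $\ord a'_i\ge\beta-i$. Hence
\[
\mult_xD+\mult_{x'}D'=\min_i(\ord a_i+n-i)+\min_i(\ord a'_i+i)\ge n .
\]
Both curves are nodal. This forces $n=4$, and $x$ is a node of $D$.

Take $t\in C$ over $\ell$. Exactly two sections $x_k,x_l$ avoid $x$ at $t$. Their coordinates $v/u$ are regular at $t$, and $\psi$ multiplies them by $w^e$. So $Z'_{kl}$ has larger multiplicity at $t$ than $Z_{kl}$. But $n=4$ means $g=10$ and $y=0$, and then \eqref{E:Y} gives $Z'_{kl}\le Z_{kl}$, a contradiction.
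\end{proof}

\begin{theorem}\label{T:rec}
The given isomorphism $(\Gamma,I)\cong(\Gamma',I')$ is induced by a unique isomorphism $X\to X'$.
\end{theorem}

\begin{proof}
Let $\tau$ be the involution of $I$ exchanging the two lines. As a topological space, $R$ is the quotient of $S$ by the relation $\nu(\zeta)\sim\nu(\tau\zeta)$, $\zeta\in I$. Let $\mathcal A\subset q_*\OO_S$ be the sheaf of functions $\varphi$ with $\varphi\nu=\varphi\nu\tau$. It contains $\OO_R$.

Away from its finitely many triple points, $R$ is analytically a smooth surface, or the union of two smooth surfaces whose scheme-theoretic intersection is a branch of $I$. So $\mathcal A=\OO_R$ there. Since $R$ is Cohen--Macaulay and $\mathcal A$ is torsion free, $\mathcal A=\OO_R$ everywhere. Thus $R$ is determined by $(S,\nu,\tau)$, and $\psi$ descends to an isomorphism $R\to R'$.

By adjunction $\omega_R=\OO_R((n-2)H)$, and likewise for $R'$. So $H$ and $H'$ differ on $R$ by a torsion line bundle. The ample divisor $R\subset X$ is simply connected, by the Lefschetz theorem. Hence this line bundle is trivial.

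As $n\ge4$, restriction gives $H^0(X,H)\cong H^0(R,H)$, and the same holds for $X'$. So $R\to R'$ extends to a projective transformation of $\PP^{g+1}$. A form of degree less than $n-1$ which vanishes on $R$ vanishes on $X$. On the other hand $X$ is cut out by forms of degree at most $\max(2,d_1,\dots,d_c)<n-1$. Therefore $X$ is the intersection of the hypersurfaces of degree less than $n-1$ containing $R$. The same holds for $X'$, so the projective transformation maps $X$ onto $X'$.

An automorphism of $X$ acting trivially on $\Gamma$ fixes $n\ge4$ points on a general line. It therefore fixes $R$ pointwise. Since $R$ spans $\PP^{g+1}$, it is the identity.
\end{proof}

\section{The main theorem}

We now allow $g=2$ as well. In that case $U^\circ=U$ is the family described in the Appendix.

\begin{theorem}\label{T:main}
Let $X$ be a general prime Fano threefold of genus $g$, with $2\le g\le10$. Let $X'$ be any prime Fano threefold with $\Gamma(X')\cong\Gamma(X)$. Then $X'\cong X$. If $g\ge3$, every isomorphism $\Gamma(X)\to\Gamma(X')$ is induced by a unique isomorphism $X\to X'$.
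\end{theorem}

\begin{proof}
Suppose first that $X=X_s$ and $X'=X_{s'}$ with $s,s'\in U^\circ$. For very general $s$ the assertion follows from Proposition \ref{P:unique} and Theorem \ref{T:rec} when $g\geq3$, and from Proposition \ref{P:two} when $g=2$. The isomorphisms between the curves, and those between the threefolds, are parametrized by schemes of finite type over $U^\circ\times U^\circ$. So the set of $s$ for which the assertion fails for some $s'\in U^\circ$ is constructible. It follows that the assertion holds for general $s$.

Now let $X'$ be arbitrary. Since $\Gamma(X')$ is a smooth curve, $H^1(N_{\ell/X'})=0$ for all its lines, and $\Gamma(X')$ deforms smoothly with $X'$. The genus $\gamma$ of the curve of lines is different for different values of $g$; it is 6865 for $g=2$ and 3 for $g=12$. Hence $X'$ has genus $g$.

Let $\cM$ be the moduli stack of prime Fano threefolds of genus $g$ with smooth curve of lines. It is irreducible and of finite type, and its stabilizers are finite (\cite{KPS}, Theorem 1.1.2). The members of $U^\circ$ cover a dense open substack $\cM^\circ$. By the first paragraph, the map from $\cM$ to the moduli space of curves of genus $\gamma$ is generically finite. So the image of $\cM\setminus\cM^\circ$ has smaller dimension than the image of $\cM$, and it does not contain $\Gamma(X)$ for general $X$. Thus $X'$ belongs to $\cM^\circ$, and the first paragraph applies.
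\end{proof}

\begin{corollary}\label{C:unpol}
Let $X$ be a very general prime Fano threefold of genus $g\le10$, and let $X'$ be a prime Fano threefold with smooth curve of lines. If $J\Gamma(X)$ and $J\Gamma(X')$ are isomorphic as unpolarized abelian varieties, then $X\cong X'$.
\end{corollary}

\begin{proof}
By Theorem \ref{T:end} and Proposition \ref{P:two}, $\End(J\Gamma(X))$ is an order in $\QQ^2$ or $\QQ^3$. Its only totally positive unit is $1$, so $J\Gamma(X)$ has only one principal polarization. Now apply the Torelli theorem for curves and Theorem \ref{T:main}.
\end{proof}

\begin{remark}\label{R:12}
For $g=12$ the curve $\Gamma$ is a plane quartic and $I\cdot I=12$ is positive. Each of the 36 even theta-characteristics of a general quartic defines an incidence curve, its Scorza correspondence, and a threefold (\cite{DK}, \cite{Mu04}). So the theta-characteristic in Mukai's theorem cannot be dropped, and genus 12 is the only one in which $\Gamma$ alone is not enough.
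\end{remark}

\section*{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

Here $g=2$, so $X$ is a double cover of $\PP^3$ branched along a smooth sextic. Let $\iota$ be the covering involution. We use the following result, which rests on Donagi's variational Torelli method \cite{Do}.

\begin{theorem}[\cite{Vo26}, Theorem 4.1(b)]\label{T:voisin}
Let $X$ be a very general sextic double solid and $X'$ a smooth one. If $J(X)$ and $J(X')$ are isogenous, then $X\cong X'$.
\end{theorem}

Let $M$ be the total space of $\OO_{\PP^3}(3)$, with fibre coordinate $w$, and let $E=\OO(6)$. Let $V$ be the affine space of equations $w^2+a_3w+a_6$, where $a_i$ is a form of degree $i$. A line of $M$ is the graph of a cubic form over a line of $\PP^3$. Thus $F$ is a vector bundle of rank 4 on $G(2,4)$, and $N=\OO(1)^2\oplus\OO(3)$. With $c=1$ and $r=h^0(N(-1))=5$, the formulas for $\dim F$ and the rank of $\cF$ are those of \S1. The variety $\cZ_1$ is an affine bundle over $F$, proper over $V$. Lemma \ref{L:jet} is immediate. We define $U$ as in \S1.

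In the proof of Proposition \ref{P:nodal} there is one new case, in which $v$ lies in the summand $\OO(3)$. Then $Av=0$ says that $A$ vanishes on this summand, that is, $\ell$ lies in the ramification locus. This is four conditions on $\cZ_1$, so it occurs only in codimension three in $V$. For the other $v$ the argument is unchanged, so Proposition \ref{P:nodal} holds. We also see that $\iota$ acts freely on a general $\Gamma$.

The image of $[\Gamma]$ in $G(2,4)$ is $48c_1(5c_1^2+16c_2)$, where $c_1,c_2$ are the Chern classes of the dual tautological bundle. Hence $\deg P=1248$, twice the classical number of tritangents of a sextic surface which meet a given line. Thus $\cZ_1\to V$ is surjective. Its fibres are reduced curves outside codimension two, and $\cZ_1$ is irreducible. Its Stein factorization is therefore \'etale outside codimension two, hence trivial, and $\Gamma$ is connected. Adjunction gives $K_\Gamma=(21-4-6)P=11P$. So $\gamma=6865$ and $n=625$.

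Proposition \ref{P:inc}(i) holds with the same proof, except that $I\to\Gamma\times\Gamma$ is only finite: $\ell$ and $\iota\ell$ meet in three points. We let $I$ act through its image cycle. As before, $T=1-I$ factors through $H^3(X,\QQ)$ and has trace $2(\gamma-n)$. In particular $T\ne0$ for every $s\in U$.

\begin{prop}\label{P:two}
For very general $s$ we have $\End(J\Gamma_s)\otimes\QQ\cong\QQ^3$. If $s'\in U$ and $\Gamma_{s'}\cong\Gamma_s$, then $X_{s'}\cong X_s$.
\end{prop}

\begin{proof}
Two lines of $M$ with distinct images in $\PP^3$ impose 14 independent conditions on $V$ if they are disjoint, and 13 if they meet. Two lines of $X_s$ with the same image are equal or exchanged by $\iota$. So the family $\cY$ contains three irreducible divisors whose complement is open in an affine bundle over an open subset of $F\times F$. The proof of Theorem \ref{T:end} now shows that $\End(J\Gamma)\otimes\QQ$ has dimension at most three.

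The involution splits $J\Gamma$, up to isogeny, into $J(\Gamma/\iota)$, of dimension 3433, and a Prym variety of dimension 3432. For very general $X$ the variety $J(X)$, of dimension 52, is simple, by the usual Lefschetz monodromy argument. The involution acts on it by $-1$. Since $T\ne0$, the image of $T$ is isogenous to $J(X)$ and lies in the Prym variety. We obtain three nonzero orthogonal idempotents. Hence $\End(J\Gamma)\otimes\QQ\cong\QQ^3$, and $J\Gamma$ has three simple factors, of dimensions 3433, 3380 and 52.

The image of the endomorphism $T'$ attached to $X_{s'}$ is nonzero and isogenous to a factor of $J(X_{s'})$, so its dimension is at most 52. It must therefore be the third factor. Hence $J(X_{s'})$ is isogenous to $J(X_s)$, and Theorem \ref{T:voisin} concludes the proof.
\end{proof}

\end{document}
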